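# Irreducibility and ℓ-independence of polarized automorphic Galois representations in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a regular algebraic, polarizable, cuspidal automorphic representation of $\mathrm{GL}_n$ over a CM or totally real field. We prove that, for $\ell$ in a set of primes of density one, all $\ell$-adic Galois representations of $\pi$ are irreducible and have the same connected algebraic monodromy group. There is no further hypothesis on $n$, the weight or the local components. The independence of $\ell$ also holds for the joint monodromy of finitely many such $\pi$.

## 1. Introduction

Kumar and Weiss [KW] distinguish Siegel modular forms of genus 2 by their Hecke eigenvalues. Their proof rests on two facts, valid for a density one set of primes $\ell$: the Galois representations are irreducible, and their joint monodromy group does not depend on $\ell$. These are cases of two general conjectures, that cuspidality implies irreducibility and that monodromy groups are independent of $\ell$. We prove the density one form of both (the second for identity components) for polarizable representations of regular weight, in every dimension.

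Write RAPC for "regular algebraic, polarizable, cuspidal", as in [BLGGT, §2.1]. For such a $\pi$ and an isomorphism $\iota:\overline{\mathbb Q}_\ell\to\mathbb C$, let $r_{\pi,\iota}$ be the associated semisimple Galois representation. We say that $\iota$ lies *over* $\ell$. Density means Dirichlet density.

**Theorem A.** *Let $F$ be CM or totally real, let $n\ge1$, and let $\pi$ be an RAPC representation of $\mathrm{GL}_n(\mathbb A_F)$. There is a set $\mathcal L$ of primes of density one such that $r_{\pi,\iota}$ is irreducible for every $\iota$ over a prime $\ell\in\mathcal L$. Moreover, its reduction is irreducible on $\mathrm{Gal}_{F(\zeta_\ell)}$.*

**Theorem B.** *Let $\pi_1,\dots,\pi_s$ be RAPC representations of $\mathrm{GL}_{n_1},\dots,\mathrm{GL}_{n_s}$ over CM or totally real subfields of a number field $K$. Let $G_\iota$ be the Zariski closure of the image of $\mathrm{Gal}_K$ under $\bigoplus_i r_{\pi_i,\iota}$.*

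1. *For $\iota$ over a density one set of primes, the groups $\iota G_\iota^\circ$ are all conjugate in $\prod_i\mathrm{GL}_{n_i}(\mathbb C)$.*
2. *Realize the representations over the completions $E_\lambda$ of a number field $E$. Let $\mathbf G_\ell$ be the identity component of the Zariski closure over $\mathbb Q_\ell$ of the image of $\bigoplus_i\bigoplus_{\lambda\mid\ell}r_{\pi_i,\lambda}$. There is a quasi-split reductive group $\mathbf G$ over $\mathbb Q$ with $\mathbf G_\ell\cong\mathbf G\times_{\mathbb Q}\mathbb Q_\ell$ for a density one set of $\ell$.*

**Corollary.** *Let $X$ be a smooth projective variety over a totally real field. Suppose that its Hodge numbers in degree $m$ are at most $1$, for every complex embedding. Then there is a reductive group $\mathbf G/\mathbb Q$ such that the connected monodromy group of $H^m(\overline X,\mathbb Q_\ell)^{\mathrm{ss}}$ is isomorphic to $\mathbf G\times\mathbb Q_\ell$ for a density one set of $\ell$.*

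### Previous results

- Irreducibility is known for all $\ell$ when $n\le3$ (Ribet, Taylor, Blasius–Rogawski). It is known for all but finitely many $\ell$ when $n\le6$ (Hui [H2], after Calegari–Gee and Xia [Xi]).
- For arbitrary $n$, Patrikis and Taylor [PT] proved it for a set of primes of *positive* density. Density one was known for "extremely regular" weights [BLGGT].
- Feng and Whitmore [FW] obtained density one when $7\nmid n$ and either $4\nmid n$ or $n/4$ is prime. Dai [Da] recently removed the condition $7\nmid n$.

Thus Theorem A was open whenever $n/4$ is a composite integer.

On independence of $\ell$, Serre [Se] treated the component group and the formal character, and Hui [H1] the semisimple rank. Larsen and Pink [LP] showed that, on a density one set, the Weyl group depends only on a Frobenius class of $\ell$. To my knowledge, Theorem B was known only in small dimension or under additional hypotheses; see [AG, H2, H3]. Chin [Ch] proved the function field analogue of its first part.

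Our theorems do not treat the remaining density zero set of primes. They also do not cover irregular weights, such as the weights $(k,2)$ allowed in [KW].

### Method

Feng and Whitmore's strategy is to factor one member of the compatible system as a tensor product and to apply potential automorphy to the factors. Their obstacle when $4\mid n$ is that the factors are not known to be odd. We add two ingredients.

**Oddness from Selmer groups (§4).** Oddness is normally an input to the Taylor–Wiles method. We run the "numerical coincidence" of [CHT] backwards. The Lie algebra of the monodromy group is a direct summand of the adjoint representation, whose Selmer group vanishes by a theorem of Thorne. The Euler characteristic formula for this summand forces complex conjugation to act on it as a Chevalley involution. It follows that every tensor factor is odd.

**One argument for all simple groups (§7).** We read off the number of roots of the monodromy group from the Galois action on Frobenius eigenvalues, and show that it drops only on a set of density zero. The use of independent splitting fields goes back to [LP] and was applied to $G_2$ in [Da]. Prescribing local tori to force a large Galois group is an idea of Prasad and Rapinchuk [PR].

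## 2. Conventions and quoted results

Number fields lie in $\overline{\mathbb Q}\subset\mathbb C$. From now on CM means imaginary CM.

A *compatible system* $\mathcal R=(r_\iota)$ over $K$ is a family of continuous semisimple representations of $\mathrm{Gal}_K$ with the following property. For $v\nmid\ell$ outside a fixed finite set, $r_\iota$ is unramified at $v$, and
$$P_v=\iota\det(x-r_\iota(\mathrm{Frob}_v))$$
is independent of $\iota$ and has coefficients in a fixed number field $E$. Any one member determines the system.

We write $G_\iota$ for the Zariski closure of the image of $r_\iota$, and $\mathfrak g_\iota$ for the derived algebra of $\operatorname{Lie}G_\iota$. We call $r_\iota$ *Lie-irreducible* if $G_\iota^\circ$ acts irreducibly.

For $\sigma\in\mathrm{Aut}(\mathbb C)$, the conjugate system ${}^\sigma\mathcal R=(r_{\sigma^{-1}\iota})$ depends only on $\sigma|_E$. Suppose the members are realized over the completions $E_\lambda$. Define $\mathbf G_\ell$ from $\bigoplus_{\lambda\mid\ell}r_\lambda$ as in Theorem B. Then $\mathbf G_\ell\times\overline{\mathbb Q}_\ell$ is the connected monodromy group, at any $\iota$ over $\ell$, of
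$$\mathcal R^{\rm tot}=\bigoplus_{\sigma:E\to\mathbb C}{}^\sigma\mathcal R .$$

Let $F$ be CM, with maximal totally real subfield $F^+$. Call $r:\mathrm{Gal}_F\to\mathrm{GL}(V)$ *odd polarized* if there is a character $\mu$ of $\mathrm{Gal}_{F^+}$ with the following property. For every complex conjugation $c$ we have $\mu(c)=-1$, and there is a nondegenerate symmetric form on $V$ with
$$\langle r(g)x,r(cgc)y\rangle_c=\mu(g)\langle x,y\rangle_c\qquad(g\in \mathrm{Gal}_F).\tag{2.1}$$
If a symmetric form satisfies (2.1) for one $c$, then for any other $c'$ the form
$$\langle x,y\rangle_{c'}=\langle x,r(cc')y\rangle_c\tag{2.2}$$
satisfies (2.1) for $c'$ and has sign $\mu(cc')$. We always choose the forms in this way.

The adjoint action on $\mathrm{End}(V)$ then extends to $\mathrm{Gal}_{F^+}$. Each $c$ acts by the involution $\theta_c$ defined by $\langle Ax,y\rangle_c=-\langle x,\theta_c(A)y\rangle_c$.

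We use the following results. In them $\pi$ is RAPC over a CM field $F$.

**(F1)** [BLGGT, Thm 2.1.1], [PT, §1]. The $r_{\pi,\iota}$ form a pure compatible system $\mathcal R_\pi$, realized over the completions of a CM field $E$ which is Galois over $\mathbb Q$. They are odd polarized and de Rham. For each embedding of $F$ their Hodge–Tate weights are distinct, and they are bounded independently of $\iota$. If $v\mid\ell$ and $\pi_v$ is unramified, then $r_{\pi,\iota}$ is crystalline at $v$, with Frobenius polynomial $P_v$.

The Hodge–Tate grading comes from a cocharacter of $G_\iota^\circ$. Hence **the weights of $G_\iota^\circ$ on $r_{\pi,\iota}$ have multiplicity one**.

**(F2)** For a compatible system, the kernel of $\mathrm{Gal}_K\to G_\iota/G_\iota^\circ$ is independent of $\iota$ [Se]. For a density one set of $\ell$, the group $\mathbf G_\ell$ is unramified, that is, quasi-split and split over an unramified extension [LP, Prop. 8.9].

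**(F3)** [BLGGT, Prop. 5.3.2]. Let $K/F$ be finite. For $\iota$ over a density one set of primes $\ell$, every irreducible subrepresentation of $r_{\pi,\iota}|_{\mathrm{Gal}_K}$ has reduction irreducible on $\mathrm{Gal}_{K(\zeta_\ell)}$.

**(F4)** [PT, Thm 1.7]. There are a CM field $M$, Galois over $\mathbb Q$, and a density one set of primes with the following property. If $\ell$ is in this set and is unramified in $M$, with Frobenius equal to complex conjugation, then $r_{\pi,\iota}$ is irreducible for all $\iota$ over $\ell$.

**(F5)** [BLGGT, Thm 4.5.1]. Let $F_1/F$ be a finite Galois extension of CM fields, and let $\iota$ lie over $\ell$, with $\zeta_\ell\notin F_1$. Let $\rho_j$ be finitely many odd polarized $\ell$-adic representations of $\mathrm{Gal}_{F_1}$, unramified almost everywhere. Assume that:

- $\ell\ge2(\dim\rho_j+1)$;
- $\rho_j$ is potentially diagonalizable above $\ell$, with distinct Hodge–Tate weights for each embedding;
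- $\bar\rho_j$ is irreducible on $\mathrm{Gal}_{F_1(\zeta_\ell)}$.

Then there are a CM field $F'\supset F_1$, Galois over $F$, and RAPC representations $\pi_j$ over $F'$ with $\rho_j|_{\mathrm{Gal}_{F'}}\cong r_{\pi_j,\iota}$.

Over an unramified extension of $\mathbb Q_\ell$, a crystalline representation is potentially diagonalizable if its Hodge–Tate weights for each embedding lie in an interval of length $\ell-2$ [BLGGT, Lemma 1.4.3]. So is its twist by a potentially crystalline character.

**(F6)** [Th, main theorem]. If $r_{\pi,\iota}$, acting on $V$, is irreducible on $\mathrm{Gal}_{F(\zeta_{\ell^\infty})}$, then $H^1_f(F^+,\mathrm{End}(V))=0$.

## 3. Frobenius tori and uniform systems

By a *system* we mean a compatible system built from systems $\mathcal R_\pi$ by restriction to finite extensions, conjugation of coefficients, direct sums and tensor products. Algebraic Hecke characters of CM fields are included, as the case $n=1$.

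Let $\mathcal R$ be a system over $K$ with connected monodromy groups. Let $X(v)\subset\overline{\mathbb Q}^\times$ be the group generated by the roots of $P_v$. Whenever $v$ and $\iota$ occur together below, we assume $v\nmid\ell$.

The semisimple part $t_v$ of $r_\iota(\mathrm{Frob}_v)$ generates an algebraic subgroup $T_v$ of a maximal torus of $G_\iota$. The map $\chi\mapsto\iota\chi(t_v)$ identifies $X^*(T_v)$ with $X(v)$. Call $v$ *generic* if $T_v$ is a maximal torus for every $\iota$.

**Lemma 3.1** (Serre). *The generic places have density one.*

*Proof.* Consider unramified places $v$ of degree one, above a prime $p$. The roots of $P_v$ are Weil numbers, they are units away from $p$, and they generate a field of bounded degree. Their valuations above $p$, normalized by $\mathrm{val}(p)=1$, are bounded by (F1) and weak admissibility. So these valuations lie in a fixed finite set.

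By Kronecker's theorem, an element of $X(v)$ whose valuations above $p$ all vanish is a root of unity, necessarily of bounded order. Hence only finitely many lattices of multiplicative relations among the roots of $P_v$ occur.

Fix $\iota$. It follows that the Frobenius elements with $\operatorname{rank}X(v)<\operatorname{rank}G_\iota$ lie in a proper closed conjugation-invariant subset of the connected group $G_\iota$. These $v$ have density zero [Ra, Thm 3]. Since $X(v)$ does not depend on $\iota$, neither does $\operatorname{rank}G_\iota$. The lemma follows. ∎

Let $\Phi_\iota(v)\subset\overline{\mathbb Q}^\times$ be the image under $\iota$ of the set of eigenvalues $\ne1$ of $\mathrm{Frob}_v$ on $\mathfrak g_\iota$. For generic $v$ this is the root system of $G_\iota$ inside $X(v)$.

Call a system *uniform* if, after a finite extension of $K$, there are density one sets $\mathcal L$ of primes and $\Sigma$ of places such that, for each $v\in\Sigma$, the set $\Phi_\iota(v)$ is the same for all $\iota$ over $\mathcal L$. Only places of degree one matter, so uniformity is insensitive to finite extensions of $K$.

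**Lemma 3.2.** *Conjugates, direct sums and tensor products of uniform systems are uniform. A direct sum of uniform systems satisfies both conclusions of Theorem B.*

*Proof.* The claim for conjugates is clear. The algebra $\mathfrak g_\iota$ of $\mathcal R\oplus\mathcal R'$ embeds in the product of those of $\mathcal R$ and $\mathcal R'$, and surjects onto each. So its set $\Phi_\iota(v)$ is the union of theirs. The tensor product has the same $\mathfrak g_\iota$ as the direct sum, because the tensor product homomorphism has central kernel.

For B(1), fix a generic $v\in\Sigma$ for the direct sum. After conjugation in $\prod\mathrm{GL}_{n_i}(\mathbb C)$, the matrix $\iota(t_v)$ is independent of $\iota$. For $\iota$ over $\mathcal L$, the groups $\iota G_\iota^\circ$ then share a maximal torus and a set of roots.

They also share their coroots. Indeed, suppose two reflections negate the same root and preserve the finite spanning set of weights. Their product is unipotent of finite order, so they are equal.

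The groups are therefore isomorphic, by isomorphisms that are the identity on the torus. Their $i$-th tautological representations have the same weights, and so are isomorphic. This proves B(1).

For B(2), apply this to the uniform system $\mathcal R^{\rm tot}$. Its $\iota$-member depends only on $\ell$, so $\Phi_{\sigma\iota}(v)=\sigma\Phi_\iota(v)$. Hence $\mathrm{Gal}_{\mathbb Q}$ preserves the common root datum on $X(v)$. This action, taken modulo the Weyl group, defines a quasi-split group $\mathbf G/\mathbb Q$.

The torus $T_v\subset\mathbf G_\ell$ is defined over $\mathbb Q_\ell$, and $X^*(T_v)\cong X(v)$ is equivariant for the map $\mathrm{Gal}_{\mathbb Q_\ell}\to\mathrm{Gal}_{\mathbb Q}$ given by $\iota$. So $\mathbf G_\ell$ is an inner form of $\mathbf G\times\mathbb Q_\ell$. By (F2) it is quasi-split for a density one set of $\ell$, and then the two groups are isomorphic. ∎

**Lemma 3.3.** *Suppose $\mathcal R^{\rm tot}$ has connected monodromy over $K$. Let $\ell_1,\dots,\ell_s$ be distinct primes, and let $T_j\subset\mathbf G_{\ell_j}$ be maximal tori. There is a place $v$, generic for $\mathcal R^{\rm tot}$ and prime to the $\ell_j$, such that $T_v\subset\mathbf G_{\ell_j}$ is $\mathbf G_{\ell_j}(\mathbb Q_{\ell_j})$-conjugate to $T_j$ for every $j$.*

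*Proof.* Choose an open subgroup of $\mathrm{Gal}_K$ whose image $U_j$ in $\mathbf G_{\ell_j}(\mathbb Q_{\ell_j})$ is pro-$\ell_j$ for each $j$. Its joint image is $\prod U_j$, since the primes are distinct.

As $U_j$ is Zariski dense, it contains an open subgroup of $\mathbf G_{\ell_j}^{\rm der}(\mathbb Q_{\ell_j})$ [Bo, Cor. 7.9]. So it contains a regular element of $T_j$. The conjugates of regular elements of $T_j(\mathbb Q_{\ell_j})$ form an open set. Now apply Chebotarev's theorem and Lemma 3.1. ∎

## 4. Complex conjugation acts as a Chevalley involution

Let $\pi$ be RAPC over a CM field $F$, and let $r=r_{\pi,\iota}$ act on $V$. Let $\mathfrak h\subset\mathrm{End}(V)$ be the reductive Lie algebra spanned by $\operatorname{Lie}G_\iota$ and the scalars.

By (2.1), the inverse adjoint of $r(g)$ is a scalar multiple of $r(cgc)$. Hence $\mathfrak h$ is stable under $\mathrm{Gal}_{F^+}$, for every $\iota$.

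**Theorem 4.1.** *Suppose $r$ is irreducible on $\mathrm{Gal}_{F(\zeta_{\ell^\infty})}$. Then for every complex conjugation $c$, the involution $\theta_c$ acts as $-1$ on some Cartan subalgebra of $\mathfrak h$.*

*Proof.* Let $d=[F^+:\mathbb Q]$, and let $c_1,\dots,c_d$ be complex conjugations at the real places of $F^+$.

The representation $\mathrm{End}(V)$ of $\mathrm{Gal}_{F^+}$ is semisimple. It has no invariants, by Schur's lemma and because $\theta_c=-1$ on scalars. Its Tate dual has no invariants, by purity. So for each direct summand $U$ of $\mathrm{End}(V)$, Poitou–Tate duality [FPR, §II.2.2] gives
$$\dim H^1_f(F^+,U)-\dim H^1_f(F^+,U^\vee(1))=t(U)-\sum_{j=1}^d\dim U^{c_j},\tag{4.1}$$
where $t(U)=\sum_{u\mid\ell}\dim_{\overline{\mathbb Q}_\ell} \big(D_{{\rm dR},u}(U)/\mathrm{Fil}^0\big)$.

First take $U=\mathrm{End}(V)$. The Hodge–Tate weights of $V$ are distinct, so $t(U)=dn(n-1)/2$. The forms are symmetric, so $\dim U^{c_j}=n(n-1)/2$. The right side of (4.1) is therefore zero. By (F6), both Selmer groups vanish.

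Both Selmer groups then vanish for the direct summand $\mathfrak h$. Let $N$ be the number of positive roots of $\mathfrak h$. For each embedding, the Hodge–Tate grading of $\mathfrak h$ comes from a cocharacter of $G_\iota^\circ$, so $t(\mathfrak h)\le dN$. Now (4.1) gives
$$\sum_{j=1}^d\dim\mathfrak h^{c_j}\le dN.\tag{4.2}$$

On the other hand, let $\mathfrak h=\mathfrak k\oplus\mathfrak p$ be the decomposition into the $+1$ and $-1$ eigenspaces of any involution. Let $\mathfrak a\subset\mathfrak p$ be a maximal abelian subspace of semisimple elements. By [KR, Prop. 5], applied to a general element of $\mathfrak a$,
$$\dim\mathfrak p-\dim\mathfrak k\le\dim\mathfrak a\le\operatorname{rank}\mathfrak h.$$
Since $\dim\mathfrak h=\operatorname{rank}\mathfrak h+2N$, we get $\dim\mathfrak k\ge N$. Equality forces $\mathfrak a$ to be a Cartan subalgebra.

By (4.2), equality holds for each $c_j$. Every complex conjugation is conjugate in $\mathrm{Gal}_{F^+}$ to some $c_j$. ∎

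## 5. Factoring the compatible system

Fix an RAPC representation $\pi$ over a CM field $F$, and put $\mathcal R=\mathcal R_\pi$. Take $E$ as in (F1), and $M\supset E$ as in (F4). Fix a finite extension $K/F$ over which $\mathcal R^{\rm tot}$ has connected monodromy.

Call $\ell$ *good* if the following hold:

- $\ell\ge2(n+1)$, $\ell$ is unramified in $K$, and $\pi$ is unramified above $\ell$;
- the Hodge–Tate weights of $\mathcal R$ lie in an interval of length $\ell-2$;
- $\ell$ lies in the density one sets of (F2), of (F4), and of (F3) for both $F$ and $K$.

The good primes have density one.

Let $M'\supset M$ be CM and Galois over $\mathbb Q$. Call $\ell$ *$M'$-auxiliary* if it is good, is unramified in $M'$, and has Frobenius in $M'$ equal to complex conjugation. "Auxiliary" alone means $M$-auxiliary. The $M'$-auxiliary primes have positive density, and $r_\iota$ is irreducible for every $\iota$ over one of them.

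Let $\iota_0$ lie over an auxiliary prime $\ell$, and let $r=r_{\iota_0}$ act on $V$. Write
$$V=\bigoplus_{a=1}^tV_a,\qquad V_a=\bigotimes_iV_{a,i}.$$
Here the $V_a$ are the irreducible summands for $G_{\iota_0}^\circ$. Each $V_{a,i}$ is a nontrivial irreducible representation of a simple ideal $\mathfrak s_i$ of $\mathfrak g_{\iota_0}$, and $i$ runs over the ideals that act nontrivially on $V_a$. Since the weights of $V$ have multiplicity one, the $V_a$ are pairwise non-isomorphic, and the weights of each $V_{a,i}$ have multiplicity one.

**Proposition 5.1.** *There are a CM field $F'$, Galois over $F$, RAPC representations $\pi_{a,i}$ of $\mathrm{GL}_{\dim V_{a,i}}(\mathbb A_{F'})$, and rank one systems $\Psi_a$ over $F'$, such that*
$$\mathcal R|_{F'}\cong\bigoplus_{a=1}^t\mathcal S_a,\qquad\mathcal S_a=\Psi_a\otimes\bigotimes_i\mathcal R_{\pi_{a,i}}.$$
*The $\iota_0$-member of $\mathcal S_a$ is $V_a$.*

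*Proof.* **Step 1: Theorem 4.1 applies.** By (F3), $r$ is irreducible over $F(\zeta_\ell)$. Suppose it is reducible over $F(\zeta_{\ell^\infty})$. Then the abelian pro-$\ell$ group $\mathrm{Gal}(F(\zeta_{\ell^\infty})/F(\zeta_\ell))$ has an eigenvector in the trace zero part of the commutant. Its character $\eta$ is nontrivial by Schur's lemma, and $r\cong r\otimes\eta$ over $F(\zeta_\ell)$. Thus $\eta^n=1$, which is impossible because $\ell>n$.

**Step 2: descent to a CM field.** An automorphism of $\mathfrak h$ that is trivial on a Cartan subalgebra is inner, and Cartan subalgebras are conjugate. So by Theorem 4.1 all $\theta_c$ have the same class in $\mathrm{Out}(\mathfrak h)$.

Let $F_1$ be the fixed field of the kernel of
$$\mathrm{Gal}_{F^+}\to\mathrm{Out}(\mathfrak h)\times\mathrm{Gal}(F/F^+).$$
Then $F\subset F_1\subset K$. All complex conjugations agree on $F_1$, so $F_1$ is CM.

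The group $\mathrm{Gal}_{F_1}$ acts on $\mathfrak h$ by inner automorphisms. It therefore preserves each $V_a$ and acts projectively on each $V_{a,i}$. By Tate's lifting theorem (see [Pa]), this projective action lifts to a continuous representation $\rho_{a,i}$, unramified almost everywhere, with determinant of finite order. For any choice of lifts, Schur's lemma gives characters $\psi_a$ with
$$V_a\cong\psi_a\otimes\bigotimes_i\rho_{a,i}.\tag{5.1}$$

**Step 3: every lift $\rho=\rho_{a,i}$ is odd polarized.** Let $c$ be a complex conjugation, and let $\mathfrak t$ be a Cartan subalgebra on which $\theta_c=-1$. Then $\theta_c$ preserves $\mathfrak s_i$ and carries $V_{a,i}$ to its dual. So there is a nondegenerate form $\beta_c$ on $V_{a,i}$, unique up to a scalar, with
$$\beta_c(Ax,y)=-\beta_c(x,\theta_c(A)y)\qquad(A\in\mathfrak s_i).\tag{5.2}$$
Taking $A\in\mathfrak t\cap\mathfrak s_i$ shows that distinct weight spaces are orthogonal. The weight spaces are lines. So $\beta_c$ is diagonal in a weight basis, and in particular it is symmetric.

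For $g\in\mathrm{Gal}_{F_1}$, the form $\beta_c(\rho(g)x,\rho(cgc)y)$ also satisfies (5.2). It therefore equals $\chi(g)\beta_c(x,y)$ for a continuous character $\chi$. Symmetry gives $\chi(cgc)=\chi(g)$, so $\chi$ extends to $\mathrm{Gal}_{F_1^+}$ with $\chi(c)=-1$.

For another complex conjugation $c'$, the form $\beta_c(x,\rho(cc')y)$ satisfies (5.2) for $c'$. So it is symmetric. By (2.2) its sign is $\chi(cc')$, and hence $\chi(c')=-1$.

**Step 4: the places above $\ell$.** Let $m=\dim\rho$, and let $u\mid\ell$ be a place of $F_1$. Di Matteo [DM] proved that if a tensor product of two representations is crystalline, then both factors become crystalline after twisting by a character and its inverse.

By (5.1), the restriction of $\rho$ at $u$ is therefore $\rho_u\otimes\eta_u$, where $\eta_u$ is a character and $\rho_u$ is crystalline. The Hodge–Tate weights of $\rho_u$ for each embedding form a translate of a subset of those of $V$. So they are distinct, and $\rho_u$ is potentially diagonalizable.

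Since $\det\rho$ has finite order, the Sen weights of $\rho$ at an embedding $\tau$ lie in a single class $x_\tau\in\frac1m\mathbb Z/\mathbb Z$. Taking determinants shows that $\chi$ has finite order, so $x_{\tau c}=-x_\tau$. Choose integers $h_\tau$ with $h_\tau/m\equiv-x_\tau$ and $h_{\tau c}=-h_\tau$.

As $F_1$ is CM, there is an algebraic character of $\mathrm{Gal}_{F_1}$ with Hodge–Tate weights $h_\tau$. Its image is the product of a finite group and a free $\mathbb Z_\ell$-module. So, up to a character of finite order, it equals $\xi^m$ for a continuous character $\xi$ unramified outside $\ell$.

Each character $\eta_u\xi$ has integral Sen weights, so it is Hodge–Tate and hence potentially crystalline. Replace $\rho$ by $\rho\otimes\xi$. It is now potentially diagonalizable, with distinct Hodge–Tate weights. It is still odd polarized by Step 3.

**Step 5: automorphy.** By (F3) for $K$, the reduction of $V_a$ is irreducible over $K(\zeta_\ell)$. By (5.1), so is each $\bar\rho_{a,i}$. Thus (F5) applies to all the $\rho_{a,i}$ at once, and gives $F'$ and the $\pi_{a,i}$.

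Each $\psi_a$ is de Rham by (5.1), so it comes from an algebraic Hecke character. The claimed isomorphism holds at $\iota_0$, and hence at every $\iota$. ∎

## 6. Three lemmas on reflection groups

Write $N(W)$ for the number of reflections in a finite reflection group $W$.

Let $V$ be a nontrivial irreducible representation of a simple Lie algebra $\mathfrak s$, with all weight multiplicities one. Let $Y$ be the rational span of the roots, $\Omega\subset Y$ the set of weights, and $W$ the Weyl group. Let $\Gamma\supset W$ be the stabilizer of $\Omega$ in $\mathrm{GL}(Y)$.

**Lemma 6.1.** *One of the following holds.*

- *(i) $\Gamma\subset\{\pm1\}W$, and every reflection in $\Gamma$ lies in $W$.*
- *(ii) $(\mathfrak s,V)$ is isomorphic to $\mathfrak{so}_{2k}$ with its standard representation, where $k\ge3$. Then $\Omega=\{\pm e_1,\dots,\pm e_k\}$, the group $\Gamma=W(B_k)$ consists of all signed permutations, and $W=W(D_k)$.*

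*Proof.* By Howe's classification [Ho, Thm 4.6.3], $V$ is one of the following:

- a symmetric or exterior power of the standard representation in type $A$, or its dual;
- the standard representation in type $B$, $C$ or $D$, or a spin or half-spin representation;
- a representation of dimension $14$, $27$, $56$ or $7$ in type $C_3$, $E_6$, $E_7$ or $G_2$, respectively.

The finite group $\Gamma$ preserves the $W$-invariant inner product, which is unique up to a scalar. It also preserves the root lattice, which is generated by the differences of weights. So it permutes the shortest vectors of that lattice, namely the short roots. This gives:

- $\Gamma=W$ in types $A_1$, $B_k$, $C_k$ ($k\neq4$), $E_7$ and $G_2$;
- $\Gamma\subset\{\pm1\}W$ in types $A_k$ and $E_6$;
- $\Gamma\subset W(B_k)$ in type $D_k$ with $k\ge5$.

In type $C_4$ only the standard representation occurs, and $\Gamma=W$. The three representations of $D_4$, the representation $\wedge^2$ of $A_3$, and the standard representations of $D_k$ give (ii). For $k\ge5$, a single sign change does not preserve the half-spin weights, so $\Gamma=W$ for these.

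The remaining representations of $A_2$, $A_3$ and $E_6$ are not self-dual, so again $\Gamma=W$. Finally, consider type $A_k$ with $k\ge4$. The $(-1)$-eigenspace of $w\in S_{k+1}$ has dimension at most $(k+1)/2<k-1$, so $-w$ is never a reflection. ∎

**Lemma 6.2.**

- *(a) A subgroup $H\subset\Gamma$ that meets every $\Gamma$-conjugacy class contained in $W$ contains $W$.*
- *(b) If $W'\subset\Gamma$ is generated by reflections and $N(W')\ge N(W)$, then either $W'=W$, or we are in case (ii) and $W'=\Gamma$.*

*Proof.* Recall Jordan's lemma: a proper subgroup of a finite group misses some conjugacy class. In case (i), the $\Gamma$-classes in $W$ are $W$-classes. So (a) is Jordan's lemma for $H\cap W$, and (b) is immediate.

Consider case (ii). In (a), Jordan's lemma shows that $H\cap W$ surjects onto $S_k$. It also contains an element that changes exactly two signs. So it contains all such elements, and it equals $W$.

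In (b), if $W'\subset W$, then $W'=W$. Otherwise $W'$ contains a single sign change. If its image in $S_k$ were intransitive, then $W'\subset W(B_a)\times W(B_{k-a})$ for some $0<a<k$, and
$$N(W')\le(k-1)^2+1<k(k-1)=N(W).$$
So the image is transitive. Being generated by transpositions, it is $S_k$. Hence $W'=\Gamma$. ∎

**Lemma 6.3** (Springer [Sp, §6]). *Let $W'$ be any finite reflection group on a $k$-dimensional rational vector space. Let $\gamma$ be a linear automorphism of finite order that normalizes $W'$. Then*
$$\deg\ \operatorname{lcm}_{w\in W'}\det(x-\gamma w)=k+N(W').$$

*Proof.* Over $\mathbb C$, choose basic invariants $f_1,\dots,f_k$, of degrees $d_i$, with $f_i\circ\gamma=\epsilon_if_i$. A vector $y$ lies in the $\zeta$-eigenspace of some element of $\gamma W'$ exactly when $\gamma y$ and $\zeta y$ are in the same $W'$-orbit. Equivalently, $(\epsilon_i-\zeta^{d_i})f_i(y)=0$ for all $i$.

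The map $(f_1,\dots,f_k)$ is finite and surjective. So the largest dimension of such an eigenspace is $\#\{i:\zeta^{d_i}=\epsilon_i\}$. Summing over $\zeta$ gives $\sum d_i=k+N(W')$. ∎

## 7. Systems with simple monodromy

Keep the notation of §5.

**Proposition 7.1.** *Suppose that for every $\iota$ over an auxiliary prime, $r_\iota$ is Lie-irreducible and $\mathfrak g_\iota$ is simple. Then $\mathcal R$ is uniform.*

*Proof.* We work over $K$. The notation $X(v)$, $T_v$ and the word "generic" refer to $\mathcal R^{\rm tot}$, and we write $X(v)$ additively. The hypothesis persists if we enlarge $M$ or discard finitely many good primes.

For generic $v$, introduce the following objects.

- $L(v)$ is the field generated by $X(v)$. It is Galois over $\mathbb Q$, and is CM or totally real by purity.
- $Y(v)\subset X(v)\otimes\mathbb Q$ is the span of the differences of the $n$ roots of the polynomial $P_v$ of $\mathcal R$.
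- $\Omega(v)\subset Y(v)$ is the set of these roots, translated to have sum zero.
- $\Gamma(v)\subset\mathrm{GL}(Y(v))$ is the stabilizer of $\Omega(v)$. It has order at most $n!$, and $\mathrm{Gal}_E$ acts on $Y(v)$ through it.
- $W_\iota(v)\subset\Gamma(v)$ is the Weyl group of $G_\iota^\circ$. It acts faithfully, as a reflection group, because every root is a difference of two weights.

Let $\mathbf W$ denote the Weyl group of $\mathbf G_\ell$. Let $\varphi_\iota\in\mathrm{Gal}_{\mathbb Q}$ be the image under $\iota$ of a fixed Frobenius lift in $\mathrm{Gal}_{\mathbb Q_\ell}$. We use the following standard fact.

> **(★)** Conjugation in $\mathbf G_\ell(\overline{\mathbb Q}_\ell)$ identifies the character groups of any two maximal tori of $\mathbf G_\ell$. It matches the roots, and the weights of each summand of $\mathcal R^{\rm tot}$. The two actions of an element of $\mathrm{Gal}_{\mathbb Q_\ell}$ differ by an element of $\mathbf W$.

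In particular, the triple $(Y(v),\Omega(v),W_\iota(v))$ is independent of $v$ up to isomorphism, and we sometimes omit $v$. Put $k=\dim Y$.

**Step 1: the local constraint.** Call the subspaces $\sigma Y(v)$, for $\sigma\in\mathrm{Gal}_{\mathbb Q}$, the *blocks*. The block $\sigma Y(v)$ is the analogue of $Y(v)$ for ${}^\sigma\mathcal R$.

At an auxiliary prime, the hypothesis shows that each block is the span of the roots of one simple factor of $\mathbf G_\ell\times\overline{\mathbb Q}_\ell$. Hence the sum $Z(v)$ of the distinct blocks is direct. By purity, complex conjugation $c$ acts on $Z(v)$ as $-1$.

Now let $\iota$ be arbitrary. Every root of $\mathbf G_\ell$ lies in a block, and $\mathbf W$ preserves each block. So a root reflection acts trivially on every block that does not contain the root. Thus $\mathbf W$ is a product over the blocks, and the factor for $Y(v)$ is $W_\iota(v)$.

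For $\sigma\in\mathrm{Gal}_{\mathbb Q}$, let $\sigma[v]\in\mathrm{GL}(Y(v))$ be the restriction of the least positive power of $\sigma$ that preserves $Y(v)$. The element $\varphi_\iota[v]$ normalizes $W_\iota(v)$. By (★), the coset $\varphi_\iota[v]W_\iota(v)$ is independent of $v$ up to isomorphism. Lemma 6.3 therefore gives a product $Q_\iota$ of cyclotomic polynomials with
$$\deg Q_\iota=k+N(W_\iota),\qquad\det(x-\varphi_\iota[v])\mid Q_\iota\quad\text{for all generic }v\nmid\ell.\tag{7.1}$$

**Step 2: the expected Weyl group.** Fix a generic place $v_0$. Enlarge $M$ to contain $L(v_0)$, and discard the prime below $v_0$. For $\iota$ over an auxiliary prime, $\varphi_\iota$ now acts on $Z(v_0)$ as $-1$. By (★), for such $\iota$,
$$\varphi_\iota\text{ acts on }Y(v)\text{ through }-W_\iota(v),\quad\text{for all generic }v\nmid\ell.\tag{7.2}$$

Each $\iota$ over an auxiliary prime has type (i) or (ii) in Lemma 6.1. There are two cases.

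- *Case I.* For every Galois CM field $M'\supset M$, infinitely many $M'$-auxiliary primes lie below some $\iota$ of type (i). Let $W(v)$ be the group generated by all reflections in $\Gamma(v)$.
- *Case II.* Otherwise, enlarge $M$ and discard finitely many primes so that every $\iota$ over an auxiliary prime has type (ii). Let $W(v)$ be the subgroup $W(D_k)$ of $\Gamma(v)=W(B_k)$.

In both cases $W(v)$ is determined by $\Omega(v)$, and Lemma 6.2 applies to $W(v)\subset\Gamma(v)$. Also, for every $M'$, infinitely many $M'$-auxiliary primes lie below some $\iota$ with $W_\iota=W$.

**Step 3: large Galois groups.** *For every Galois CM field $M'\supset M$, there is a generic $v$ such that each element of $W(v)$ is induced by an element of $\mathrm{Gal}_{M'}$ acting trivially on all blocks other than $Y(v)$.*

Write $W(v_0)=\{w_1,\dots,w_s\}$. Choose $\iota_1,\dots,\iota_s$ over distinct $M'$-auxiliary primes $\ell_j$, with $W_{\iota_j}=W$. Regard $w_j$ as an element of the Weyl group of $\mathbf G_{\ell_j}$ that is trivial on the other blocks.

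The group $\mathbf G_{\ell_j}$ is unramified. So every element of the Frobenius coset of $\mathbf W$ is the action of Frobenius on some unramified maximal torus: apply Lang's theorem to the special fibre of a reductive model, and lift the torus. In particular there is a maximal torus $T_j$ on which Frobenius acts on $Z(v_0)$ as $-w_j$, under an identification as in (★).

Apply Lemma 3.3 to the $T_j$ to obtain $v$. The element $c\varphi_{\iota_j}$ lies in $\mathrm{Gal}_{M'}$ and is trivial on the blocks other than $Y(v)$. On $Y(v)$ it acts as the image of $w_j$ under some isomorphism $(Y(v_0),\Omega(v_0))\cong(Y(v),\Omega(v))$.

Any two such isomorphisms differ by an element of $\Gamma(v)$. So the subgroup of $\Gamma(v)$ generated by the $c\varphi_{\iota_j}$ meets every $\Gamma(v)$-class in $W(v)$. Lemma 6.2(a) proves the claim.

**Step 4: $N(W_\iota)\ge N(W)$ for all $\iota$ over a density one set of primes.** Put $M_0=M$. Inductively, let $v_m$ be given by Step 3 for $M'=M_{m-1}$, and put $M_m=M_{m-1}L(v_m)$. This is again a Galois CM field.

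Let $\mathcal Q$ be the finite set of products of cyclotomic polynomials having degree less than $k+N(W)$. For $Q\in\mathcal Q$, put
$$A_m(Q)=\{\sigma\in\mathrm{Gal}_{\mathbb Q}:\ \det(x-\sigma[v_j])\text{ divides }Q\text{ for }1\le j\le m\}.$$
This is a union of cosets of $\mathrm{Gal}_{M_m}$. We claim that its Haar measure satisfies
$$\operatorname{vol}A_m(Q)\le(1-1/n!)\operatorname{vol}A_{m-1}(Q).\tag{7.3}$$

Write $v=v_m$. Let $H\subset\mathrm{Gal}_{M_{m-1}}$ be the subgroup acting trivially on the blocks other than $Y(v)$. Let $W'$ be generated by the reflections in the image of $H$ in $\Gamma(v)$, and let $H'\subset H$ be the preimage of $W'$. By Step 3, $W'\supset W(v)$.

The stabilizer of $Y(v)$ in $\mathrm{Gal}_{\mathbb Q}$ normalizes $H$. So every $\sigma[v]$ normalizes $W'$. Moreover, since $H'$ is trivial on the other blocks,
$$(\sigma h)[v]=\sigma[v]\cdot h|_{Y(v)}\qquad(h\in H').$$
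Thus, as $h$ runs over $H'$, the element $(\sigma h)[v]$ is equidistributed in $\sigma[v]W'$.

We have $\deg Q<k+N(W')$. By Lemma 6.3, some element of $\sigma[v]W'$ has characteristic polynomial not dividing $Q$. So at least $1/n!$ of each coset $\sigma H'$ lies outside $A_m(Q)$. Since $A_{m-1}(Q)$ is a union of such cosets, (7.3) follows.

The set $A_m(Q)$ is stable under conjugation by $\mathrm{Gal}_E$, so it has at most $[E:\mathbb Q]$ conjugates in $\mathrm{Gal}_{\mathbb Q}$. Suppose $N(W_\iota)<N(W)$ and $\ell$ lies below none of $v_1,\dots,v_m$. Then (7.1) gives $Q_\iota\in\mathcal Q$ and $\varphi_\iota\in A_m(Q_\iota)$. By Chebotarev's theorem, the primes lying below such an $\iota$ have upper density at most
$$|\mathcal Q|\,[E:\mathbb Q]\,(1-1/n!)^m.$$
Letting $m\to\infty$ proves the assertion.

By Lemma 6.2(b), there is now a density one set $\mathcal L$ of good primes, unramified in $M$, with the following property. For each $\iota$ over $\mathcal L$, either $W_\iota=W$, or we are in Case II and $W_\iota=\Gamma$.

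**Step 5: $r_\iota$ is Lie-irreducible for $\iota$ over $\mathcal L$.** As in [H2, FW], we apply potential automorphy to a polarized summand.

Let $r_\iota$ act on $V$. The set $\Omega$ is the set of weights of an irreducible representation with Weyl group $W$. So $W$, and hence $W_\iota$, is transitive on the vertices of the convex hull of $\Omega$. The weights have multiplicity one, so a single $G_\iota^\circ$-irreducible summand $U\subset V$ contains all the vertex weight spaces.

An element of $r_\iota(\mathrm{Gal}_F)$, multiplied by a suitable element of $G_\iota^\circ$, normalizes the maximal torus. It then permutes the weights linearly, and so preserves the vertices. Hence $U$ is stable under $\mathrm{Gal}_F$.

Choose a $\theta_c$-stable Cartan subalgebra of the algebra $\mathfrak h$ of §4. The form $\langle\ ,\ \rangle_c$ pairs the weight line $\omega$ nontrivially with the weight line $-\omega\circ\theta_c$. This linear permutation of the weights also preserves the vertices. So the form is nonzero on $U$, and it is nondegenerate there because $U$ is irreducible. Thus $U$ is odd polarized.

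Since $\ell$ is good, (F5) applies to $U$. Over a finite extension, $U$ is therefore the $\iota$-member of a system $\mathcal R_{\pi'}$.

Pass to a field over which $\mathcal R\oplus\mathcal R_{\pi'}$ has connected monodromy, and take a generic place prime to $\ell$ for this sum. The Frobenius eigenvalues of $\mathcal R_{\pi'}$ form a subset of those of $\mathcal R$, and this subset contains all the vertices.

Now read this statement at some $\iota_0$ over an auxiliary prime, as a statement about weights of the joint monodromy group. The highest weight $\omega$ of the irreducible representation $r_{\iota_0}$ is a vertex, so it is a weight of $r_{\pi',\iota_0}$. For no positive root $\alpha$ is $\omega+\alpha$ a weight of $r_{\pi',\iota_0}$. So $r_{\pi',\iota_0}$ contains $r_{\iota_0}$. Hence $\dim U=n$, as required.

**Step 6: the roots.** Let $\iota$ lie over $\mathcal L$. By Step 5, the root lattice of $G_\iota^\circ$ is generated by the differences of the roots of $P_v$. So it is independent of $\iota$. The set $\Phi_\iota(v)$ consists of the primitive vectors of this lattice that are negated by a reflection in $W_\iota(v)$.

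Uniformity therefore follows once we know that $W_\iota=W$ for all $\iota$ over $\mathcal L$. It remains to exclude $W_\iota=\Gamma$ in Case II.

In Case II, *$\mathrm{Gal}_M$ acts on $Y(v)$ through $W(v)$ for every generic $v$.* Indeed, let $\sigma\in\mathrm{Gal}_M$. By Chebotarev's theorem there is some $\iota'$, over a good prime that is unramified in $ML(v)$ and prime to $v$, with $\varphi_{\iota'}=\sigma c$ on $ML(v)$. That prime is auxiliary, so $W_{\iota'}=W$. By (7.2), $\sigma$ acts through $W(v)$.

Suppose that $W_\iota=\Gamma$ for some $\iota$ over $\ell\in\mathcal L$. By the description of the roots above, $\mathfrak g_\iota$ has type $C_k$. Since $\mathbf G_\ell$ is unramified, the corresponding factor of its adjoint group is $\mathrm{Res}_{L/\mathbb Q_\ell}\mathrm{PGSp}_{2k}$ for an unramified extension $L/\mathbb Q_\ell$.

The subgroup $\mathrm{SL}_2^k\subset\mathrm{Sp}_{2k}$ contains a maximal torus which is the product of a split torus and the norm one torus of $L(\sqrt\ell)/L$. So $\mathbf G_\ell$ has a maximal torus for which some element of inertia acts on $Y$ by a single sign change. By Lemma 3.3, this torus is conjugate to $T_v$ for some generic $v$.

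But $\ell$ is unramified in $M$, so inertia lies in $\mathrm{Gal}_M$. A single sign change does not lie in $W(D_k)$. This contradiction completes the proof. ∎

## 8. Proofs of the main results

Suppose first that $F$ is totally real. Take its compositum with an imaginary quadratic field that ramifies at a prime where $F$ and $\pi$ are unramified. The base change of $\pi$ to this CM field is cuspidal [AC], and hence RAPC. The theorems for the base change imply those for $\pi$. So we may assume that the base fields are CM.

**Theorem 8.1.** *For every RAPC representation $\pi$ over a CM field, $\mathcal R_\pi$ is uniform.*

*Proof.* We use induction on $n$, over all CM fields at once. For $n=1$ the sets $\Phi_\iota(v)$ are empty.

Let $n\ge2$. If the hypothesis of Proposition 7.1 holds, we are done. Otherwise there is an $\iota_0$ over an auxiliary prime such that either $r_{\iota_0}$ is not Lie-irreducible, or $\mathfrak g_{\iota_0}$ has at least two simple factors. In either case every $V_{a,i}$ in Proposition 5.1 has dimension less than $n$.

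By induction, the systems $\mathcal R_{\pi_{a,i}}$ are uniform. By Lemma 3.2, so is $\mathcal R_\pi|_{F'}$, and hence so is $\mathcal R_\pi$. ∎

**Proof of Theorem B.** Combine Theorem 8.1 with Lemma 3.2. ∎

**Proof of Theorem A.** By Theorem B, there are an integer $t$ and a density one set $\mathcal L$ such that $r_{\pi,\iota}$ has exactly $t$ irreducible $G_\iota^\circ$-summands for every $\iota$ over $\mathcal L$. The auxiliary primes have positive density, so we can choose $\iota_0$ over an auxiliary prime in $\mathcal L$. Proposition 5.1 gives
$$\mathcal R_\pi|_{F'}\cong\mathcal S_1\oplus\dots\oplus\mathcal S_t.$$

Since $r_{\pi,\iota_0}$ is irreducible, conjugation by $\mathrm{Gal}_F$ permutes the $\iota_0$-members of the $\mathcal S_a$ transitively. A compatible system is determined by one member, so $\mathrm{Gal}_F$ permutes the systems $\mathcal S_a$ transitively.

Now let $\iota$ lie over $\mathcal L$. There are only $t$ irreducible $G_\iota^\circ$-summands, so they are exactly the $\iota$-members of the $\mathcal S_a$. They are pairwise non-isomorphic, because the weights have multiplicity one. A nonzero $\mathrm{Gal}_F$-subrepresentation contains one of them, and by transitivity it contains them all. So $r_{\pi,\iota}$ is irreducible.

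The statement about reductions follows from (F3), after removing a set of primes of density zero. ∎

**Proof of the Corollary.** The semisimplified cohomology is a pure, regular, totally odd, polarized compatible system [PT, §2]. By [PT, Thm 2.1], over a finite extension it is a direct sum of systems $\mathcal R_\pi$. It is therefore uniform, and the proof of B(2) in Lemma 3.2 applies with $E=\mathbb Q$. ∎
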